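\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\G}{\mathcal G}
\begin{document}

\begin{center}
{\Large Non-equilibrium relaxation of the two-dimensional\\ Ising model: a proof that $z\le 23/8$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract}

\smallskip
The dynamical critical exponent of the square-lattice Ising model is proved to satisfy $z\le 23/8=2.875$. For the continuous-time Metropolis or heat-bath dynamics at the critical point, the magnetization relaxes from the all-up state at least as fast as $t^{-1/23}$, up to a logarithmic factor. The relaxation and mixing times of a square of size $L$ with plus boundary condition are at most $L^{23/8}$, again up to logarithms. The previously published upper bound was a power of $L$ with an unspecified exponent. The proof rests on an exact lattice identity which realizes a dilation of the critical system by single spin flips.

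\section{Introduction}

The decay of the magnetization from the fully ordered state gives direct access to critical slowing down. According to dynamic scaling,
\begin{equation}
m(t)\sim t^{-\beta/z\nu}=t^{-1/(8z)}
\label{NER}
\end{equation}
at the critical point in two dimensions, and the relaxation time of a system of size $L$ grows as $L^z$. Ito \cite{Ito} used eq.~(\ref{NER}) to obtain the Monte Carlo estimate $z=2.165\pm0.010$. Later numerical work gave $2.1667(5)$ \cite{NB}, and the five-loop $\epsilon$ expansion gave $2.14(2)$ \cite{Adz}. These values depend on extrapolation or resummation, and they do not bound the true asymptotic exponent.

Rigorous numerical bounds have been available only from below. The variational bound $z\ge7/4$ \cite{AH} was improved to $z\ge2$ by Masaoka, Soejima and Watanabe \cite{MSW}. From above, Lubetzky and Sly \cite{LS} proved that the relaxation time is at most $L^{c}$ for every boundary condition, with an unspecified constant $c$. Hu \cite{Hu} derived a power-law decay of the autocorrelation from polynomial finite-volume estimates, and Ganguly and Gheissari \cite{GG} proved polynomial mixing with plus boundary condition in the ordered phase. To my knowledge, no numerical upper bound on $z$ has been published.

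This paper proves
\begin{equation}
z\le 3-\beta/\nu=23/8,
\end{equation}
both for the exponent in eq.~(\ref{NER}) and for the finite-size exponent with plus boundary condition. No scaling hypothesis is used.

The idea is to freeze the spins of a square one at a time, layer by layer, and to follow the mean value of an increasing observable. Moving the boundary of the frozen region is equivalent to dilating the configuration, and at the critical point a dilation can be written exactly as a sum of single spin flips. An observable which relaxes very slowly is insensitive to such flips, so its mean hardly changes. It then has almost the same value in the all-up and all-down states, and is almost constant. The number of layers contributes a factor $L$ to the estimate, and the size of the total magnetization contributes $L^{15/8}$.

Section~2 states the bounds and derives the dilation identity. Section~3 applies it to the relaxation, and Section~4 is a summary. An equilibrium estimate is proved in Appendix~A.

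\section{Two-dimensional Ising model}

\subsection{Dynamics and bounds}

The equilibrium weight is $\exp(K\sum_{\langle xy\rangle}\sigma_x\sigma_y)$, and throughout
\begin{equation}
K=K_c=\tfrac12\log(1+\sqrt2),\qquad\text{so that}\qquad
{\rm e}^{-2Ks}=\sqrt2-s\quad(s=\pm1).
\label{CRIT}
\end{equation}
For $x=(i,j)\in\mathbb Z^2$ put $|x|=\max(|i|,|j|)$. Let $\Lambda_r=\{x:|x|\le r\}$, with $\Lambda_{-1}=\emptyset$. The Gibbs measure on $\Lambda_L$ with all outside spins equal to $+1$ is denoted by $\mu_L$.

Let $\sigma^x$ be the configuration $\sigma$ with the spin at $x$ reversed. This flip occurs in continuous time at a rate $c_x(\sigma)>0$. The rates are assumed to be of finite range, invariant under translations and under global spin reversal, and in detailed balance with the equilibrium weight. They are also assumed to be attractive: $c_x$ increases with the other spins when $\sigma_x=-1$, and decreases with them when $\sigma_x=+1$. The Metropolis rate
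\begin{equation}
c_x(\sigma)=\min\Big\{1,\exp\Big(-2K\sigma_x\sum_{y\sim x}\sigma_y\Big)\Big\}
\end{equation}
and the heat-bath rate are examples. The word ``increasing'' is always meant in the weak sense. The letters $c$ and $C$ denote positive constants which depend only on the rates and may change from line to line.

On $\Lambda_L$ with plus boundary condition, the generator and the semigroup are
\begin{equation}
\G f(\sigma)=\sum_{x\in\Lambda_L}c_x(\sigma)[f(\sigma^x)-f(\sigma)],\qquad P_t={\rm e}^{t\G}.
\end{equation}
The relaxation time $\tau_L$ is the inverse of the spectral gap of $-\G$. The mixing time $t_{\rm mix}(L)$ is the first time at which the distribution is within total variation distance $1/4$ of $\mu_L$ for every initial state. On the infinite lattice, $m(t)$ is the mean of $\sigma_0(t)$ for the all-up initial state, and $A(t)=\langle\sigma_0(0)\sigma_0(t)\rangle$ is the equilibrium autocorrelation.

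\begin{theorem}
For all $L\ge2$ and $t\ge2$,
\begin{align}
\tau_L&\le CL^{23/8}(\log L)^{5/2}, &
t_{\rm mix}(L)&\le CL^{23/8}(\log L)^{7/2},\label{FIN}\\
m(t)&\le Ct^{-1/23}(\log t)^{7/46}, &
A(t)&\le Ct^{-2/23}(\log t)^{7/23}.\label{INF}
\end{align}
In particular, each of the relations $m(t)=t^{-1/(8z)+o(1)}$, $A(t)=t^{-1/(4z)+o(1)}$ and $\tau_L=L^{z+o(1)}$ implies $z\le23/8$.
\end{theorem}

The following known facts are used.
\begin{enumerate}
\item Attractive dynamics with ordered initial states and boundary conditions can be coupled so that the order is preserved. In particular, $P_t$ maps increasing functions to increasing functions \cite{Lig}.
\item Increasing functions have non-negative covariance under any boundary condition, and their means increase with the boundary condition (FKG). In non-negative fields, spin correlations increase with the couplings and fields (Griffiths), and truncated two-point functions decrease with the fields (GHS) \cite{FV,GHS}.
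\item At the critical point \cite{DHN,CHI},
\begin{equation}
\mu_r(\sigma_0)\le C(r+1)^{-1/8}.
\label{ARM}
\end{equation}
\end{enumerate}

\subsection{An identity at the critical point}

From now on the site $(i,j)$ is labelled by $k=i+j$ and $l=i-j$, so that $k\equiv l\pmod2$. The nearest neighbors of $x=(k,l)$ are the four sites $(k\pm1,l\pm1)$, and
\begin{equation}
|x|=\tfrac12(|k|+|l|).
\end{equation}
The sites with a given $k$ are called row $k$. For $x=(k,l)$ define
\begin{align}
u_x^\pm&=\exp[-2K\sigma_x(\sigma_{k\pm1,l-1}+\sigma_{k\pm1,l+1})],\\
v_x&=\tfrac12\sigma_x\big[(l-\tfrac12)\sigma_{k,l-2}-(l+\tfrac12)\sigma_{k,l+2}\big],\\
a_x&=(k+v_x)u_x^+,\qquad a_x^*=(k-v_x)u_x^-,\qquad \rho_x=a_x-a_x^*.
\end{align}

These definitions have the following origin, which is not needed in the proofs. The factor $u_x^+$ is the flip rate of K\"unsch's irreversible dynamics, which preserves the Ising measure \cite{Kun,GB}. The two terms of $a_x$ are modelled on the energy and the energy current of the quantum Ising chain, whose Hamiltonian commutes with the diagonal transfer matrix \cite{SM}. Weighted sums of such densities are familiar as lattice approximations to conformal generators \cite{KS}. Here the weights are linear in the coordinates, so that $a_x$ acts as a signed flip rate for a dilation.

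\begin{lemma}\label{LID}
If $\sigma$ and $\sigma'$ differ at finitely many sites, then
\begin{equation}
\sum_{x\in\mathbb Z^2}[\rho_x(\sigma)-\rho_x(\sigma')]=0.
\end{equation}
\end{lemma}

\begin{proof}
Each sum below stands for the termwise difference of its values at $\sigma$ and $\sigma'$. All sums are therefore finite, and constant terms drop out. Put
\[
E_k=\sum_{l\equiv k}\sigma_{k,l}\sigma_{k,l+2},\qquad
S_k=\sum_{x\in\text{row }k}a_x-\sum_{x\in\text{row }k+1}a_x^*.
\]
Since $\sum_x\rho_x=\sum_kS_k$, it suffices to prove the telescoping formula
\begin{equation}
S_k=(k+1)E_{k+1}-kE_k.
\label{TEL}
\end{equation}

Rows $k$ and $k+1$ form a zigzag chain with one spin $s_l$ for each integer $l$. Let $e_l=s_ls_{l+1}$. At position $l$, the factor which enters $S_k$ is $u^+$ in row $k$ and $u^-$ in row $k+1$. By eq.~(\ref{CRIT}) it is in both cases
\[
w_l=(\sqrt2-e_{l-1})(\sqrt2-e_l).
\]
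At the same position, $v_l=\frac12[(l-\frac12)e_{l-2}e_{l-1}-(l+\frac12)e_le_{l+1}]$. Thus
\begin{equation}
S_k=k\sum_{l\equiv k}w_l-(k+1)\sum_{l\not\equiv k}w_l+\sum_lv_lw_l.
\label{SK}
\end{equation}

Put $B=\sum_le_l$. Since $e_{l-1}e_l=s_{l-1}s_{l+1}$,
\begin{equation}
\sum_{l\equiv k}w_l=E_{k+1}-\sqrt2B,\qquad
\sum_{l\not\equiv k}w_l=E_k-\sqrt2B.
\label{S1}
\end{equation}
For the last sum in eq.~(\ref{SK}), let $b_l=2e_{l-1}e_l-\sqrt2(e_{l-1}+e_l)$. Using $e_l^2=1$ one finds
\[
e_{l-1}e_lw_{l+1}-e_le_{l+1}w_l=(2e_l-\sqrt2)(e_{l-1}-e_{l+1})=b_l-b_{l+1}.
\]
Shifting $l$ by one in the first term of $v_l$, and then summing by parts, gives
\begin{equation}
\sum_lv_lw_l=\frac12\sum_l(l+\tfrac12)(b_l-b_{l+1})
=\frac12\sum_lb_l=E_k+E_{k+1}-\sqrt2B.
\label{S2}
\end{equation}
Substitution of eqs.~(\ref{S1}) and (\ref{S2}) in eq.~(\ref{SK}) yields eq.~(\ref{TEL}).
\end{proof}

Let $U\subset\Lambda_L$, freeze the spins outside $U$, and let $\pi$ be the resulting Gibbs measure. For $x\in U$ we have $\pi(\sigma^x)/\pi(\sigma)=u_x^+u_x^-$. Reversing $\sigma_x$ inverts $u_x^+$ and changes the sign of $v_x$. Hence
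\[
\pi(\sigma^x)a_x(\sigma^x)=\pi(\sigma)a_x^*(\sigma),
\]
and for every function $f$,
\begin{equation}
\sum_{x\in U}\pi\big(a_x[f(\sigma^x)-f(\sigma)]\big)
=-\pi\Big(f\sum_{x\in U}\rho_x\Big)
=\Cov_\pi\Big(f,\sum_{x\notin U}\rho_x\Big).
\label{PARTS}
\end{equation}
For the second equality, take $f=1$ in the first to see that $\sum_{x\in U}\rho_x$ has mean zero, and then apply Lemma~\ref{LID}. In sums over frozen sites, terms which are constant are omitted, so that only finitely many remain.

The lattice reflection which exchanges $k$ and $l$ gives functions $\tilde a_x$ and $\tilde\rho_x$ which also satisfy eq.~(\ref{PARTS}). Define
\begin{equation}
V=\sum_{x\notin U}(\rho_x+\tilde\rho_x),\qquad
I_\pi(f)=\sum_{x\in U}\pi\big(|f(\sigma^x)-f(\sigma)|\big).
\end{equation}
Since $|a_x|$ and $|\tilde a_x|$ are at most $CL$ on $\Lambda_L$,
\begin{equation}
\Cov_\pi(f,V)\le CL\,I_\pi(f).
\label{WARD}
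\end{equation}

\subsection{Boundary effect}

As in Rellich's identity for the Laplacian on a star-shaped domain \cite{Rel}, the boundary term $V$ is useful when it has a definite sign. Here this means that $V$ is increasing. Two families of measures $\pi$ will be needed.

\begin{itemize}
\item A \emph{plus state of radius $r$}, where $0\le r\le L$, has $\Lambda_{r-1}\subset U\subset\Lambda_r$. All spins outside $U$ are $+1$.
\item A \emph{minus state of radius $r$}, where $r_0\le r\le L$, has $U=\Lambda_L\setminus H$ with $\Lambda_{r-1}\subset H\subset\Lambda_r$. The spins are $-1$ on $H$ and $+1$ outside $\Lambda_L$.
\end{itemize}
The absolute constant $r_0\ge2$ is fixed in the next proof. In both cases let $R=\{y\in U:|y|=r\}$ be the set of free sites in layer $r$.

\begin{lemma}\label{LBD}
For every plus or minus state $\pi$ of radius $r$ and every increasing function $f$,
\begin{equation}
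\sum_{y\in R}\Cov_\pi(f,\sigma_y)\le\frac{CL}{r+1}\,I_\pi(f).
\end{equation}
\end{lemma}

\begin{proof}
By eq.~(\ref{WARD}) and the FKG inequality, it suffices to show that
\begin{equation}
V-c(r+1)\sum_{y\in R}\sigma_y\quad\text{is increasing.}
\label{MONO}
\end{equation}

Let $F$ be a set of sites all frozen at the same value $s$. Put $n_y=(1-s\sigma_y)/2$, which vanishes on $F$, and $\theta=\sqrt2-1$. For $x=(k,l)\in F$,
\begin{align*}
u_x^\pm&=(\theta+2n_{k\pm1,l-1})(\theta+2n_{k\pm1,l+1}),\\
v_x&=-\tfrac12+(l+\tfrac12)n_{k,l+2}+(-l+\tfrac12)n_{k,l-2}.
\end{align*}
Therefore
\begin{equation}
\rho_x=\sum_{\epsilon=\pm1}(\epsilon k-\tfrac12)\,u_x^\epsilon
+\sum_{\epsilon=\pm1}(\epsilon l+\tfrac12)\,n_{k,l+2\epsilon}\,(u_x^++u_x^-).
\label{RHO}
\end{equation}
Call the terms of the first sum \emph{face terms} and those of the second \emph{diagonal terms}. Each term is a numerical \emph{weight}, $\epsilon k-\frac12$ or $\epsilon l+\frac12$, times a polynomial in $n$ with non-negative coefficients.

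If $x=(k,l)$ and $x'=(k+2,l)$ both lie in $F$, then $u_x^+=u_{x'}^-$. We merge these two face terms into a single term of weight
\[
(k-\tfrac12)+(-k-2-\tfrac12)=-3.
\]
A face term is thus left unmerged only if $(k+2\epsilon,l)\notin F$. A diagonal term is present only if $(k,l+2\epsilon)\notin F$. The same description holds for $\tilde\rho_x$, with $k$ and $l$ exchanged.

\medskip\noindent\emph{Plus states.}
Take $F=\mathbb Z^2\setminus U$ and $s=+1$. Sites of $F$ have norm at least $r$, and sites of $U$ have norm at most $r$. An unmerged face term therefore has $|k+2\epsilon|\le|k|$, that is, $\epsilon k\le-1$. In the same way a diagonal term has $\epsilon l\le-1$. All weights are negative.

Let $y=(k,l)\in R$, and choose $\eta=\pm1$ with $\eta l=|l|$. The site $(k,l+2\eta)$ has norm $r+1$ and lies in $F$. Its diagonal term with $\epsilon=-\eta$ contains the monomial $-2\theta^2(|l|+\frac32)n_y$. Likewise the reflected sum contains $-2\theta^2(|k|+\frac32)n_y$. Since $|k|+|l|=2r$, all non-constant coefficients of
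\[
V+2\theta^2(2r+3)\sum_{y\in R}n_y
\]
are non-positive. Here $n=(1-\sigma)/2$, so eq.~(\ref{MONO}) follows.

\medskip\noindent\emph{Minus states.}
The part of $V$ which comes from outside $\Lambda_L$ is increasing, by the previous case with $U=\Lambda_L$. For the remaining part take $F=H$ and $s=-1$, so that $n=(1+\sigma)/2$. Call a site $y\notin H$ \emph{exposed} if it lies in $\Lambda_r$ or has a nearest neighbor in $H$. Every site of $R$ is exposed.

First consider the terms of negative weight. Sites of $H$ have norm at most $r$, and all other sites have norm at least $r$. An unmerged face term therefore has $\epsilon k\ge-1$, and a diagonal term has $\epsilon l\ge-1$. All weights are thus at least $-3$. A diagonal term has negative weight only if $\epsilon l=-1$, and in that case $(k,l+2\epsilon)$ has the same norm as $x$ and is exposed. Consequently the terms of negative weight depend only on exposed spins. Each spin enters a bounded number of them, so one flip changes their sum by at most an absolute constant $C_1$.

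The terms of positive weight add up to a polynomial with non-negative coefficients. We claim that for every exposed site $y$ the coefficient of the monomial $n_y$ in it is at least $2\theta^2(r-\frac32)$.
\begin{enumerate}
\item Suppose $y=(k,l)\in\Lambda_r\setminus H$, so that $|k|+|l|=2r$. Passing to the reflected sum if necessary, assume $|l|\ge r$, and let $\epsilon$ be the sign of $l$. The site $(k,l-2\epsilon)$ lies in $\Lambda_{r-1}\subset H$. Its diagonal term with this $\epsilon$ contains $2\theta^2(|l|-\frac32)n_y$.
\item Suppose $y\notin\Lambda_r$ is a neighbor of $x=(k,l)\in H$. Then $|x|=r$ and $y=(k+\epsilon,l+\epsilon')$ with $\epsilon k=|k|$ and $\epsilon'l=|l|$. Passing to the reflected sum if necessary, assume $|k|\ge r$. The face term with $u_x^\epsilon$ is unmerged, because $(k+2\epsilon,l)$ has norm $r+1$. It contains $2\theta(|k|-\frac12)n_y$.
\end{enumerate}
This proves the claim. Fix $r_0\ge2$ so that $2\theta^2(r-\frac32)-C_1\ge\theta^2(r+1)$ for $r\ge r_0$. Raising an exposed free spin then increases $V$ by at least $\theta^2(r+1)$, and raising any other free spin does not decrease it. This gives eq.~(\ref{MONO}).
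\end{proof}

\section{Critical relaxation}

In this section $f$ is an increasing function of the spins in $\Lambda_L$. Write $\osc f=\max f-\min f$. This equals $f(+)-f(-)$, where $+$ and $-$ are the all-up and all-down configurations. Put
\begin{equation}
\delta=\max_\sigma|\G f(\sigma)|,\qquad M_L=L^{15/8}(\log L)^{1/2}.
\end{equation}

\subsection{Response to single spin flips}

The quantity $I_\pi(f)$ is controlled by $\delta$, although $\pi$ is not the stationary measure of $\G$. The reason is that all frozen spins inside $\Lambda_L$ have the same sign.

\begin{lemma}\label{LINF}
For every plus or minus state $\pi$,
\begin{equation}
I_\pi(f)\le C\big(M_L\,\delta+L^{-2}\osc f\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $s=+1$ for a plus state and $s=-1$ for a minus state, so that $\sigma_x=s$ on $\Lambda_L\setminus U$. Let $\G_U$ be the part of $\G$ which flips spins in $U$. It is reversible with respect to $\pi$.

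Since $f$ is increasing, $s[f(\sigma^x)-f(\sigma)]\le0$ whenever $\sigma_x=s$. On the support of $\pi$ we therefore have
\[
s\,\G_Uf\ge s\,\G f\ge-\delta.
\]
Also $\pi(\G_Uf)=0$. The positive and negative parts of $s\,\G_Uf$ thus have the same mean, and
\begin{equation}
\pi(|\G_Uf|)\le2\delta.
\label{L1}
\end{equation}

Let $M=\sum_{x\in U}\sigma_x$. A flip in $U$ changes $M$ by $\pm2$ and changes $f$ in the same direction. By reversibility,
\begin{equation}
-\pi(M\,\G_Uf)=\sum_{x\in U}\pi\big(c_x|f(\sigma^x)-f(\sigma)|\big)\ge c\,I_\pi(f).
\label{DIR}
\end{equation}
Appendix~A shows that, for a suitable constant $C_2$,
\begin{equation}
\pi(|M|>C_2M_L)\le2L^{-6}.
\label{TAIL}
\end{equation}
By eq.~(\ref{L1}), the event $|M|\le C_2M_L$ contributes at most $2C_2M_L\delta$ to the left side of eq.~(\ref{DIR}). On its complement use $|M|\le CL^2$ and $|\G_Uf|\le CL^2\osc f$. By eq.~(\ref{TAIL}), that contribution is at most $CL^{-2}\osc f$.
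\end{proof}

\subsection{Finite lattice}

\begin{proposition}
There is $L_0$ such that, for $L\ge L_0$ and every increasing $f$,
\begin{equation}
\osc f\le T_L\max_\sigma|\G f(\sigma)|,\qquad T_L=CL^{23/8}(\log L)^{5/2}.
\label{MAIN}
\end{equation}
\end{proposition}

\begin{proof}
Put $Q=M_L\delta+L^{-2}\osc f$. Let $\pi$ be a plus or minus state of radius $r$ with $R\ne\emptyset$, and let $s$ be its sign. By Lemmas~\ref{LBD} and \ref{LINF}, some $y\in R$ satisfies
\[
\Cov_\pi(f,\sigma_y)\le\frac{CLQ}{(r+1)|R|}.
\]
Freeze this spin at the value $s$. The result is a state of the same sign and radius, with $|R|$ smaller by one. Since $\pi(\sigma_y=s)\ge(1+{\rm e}^{8K})^{-1}$,
\begin{equation}
s\,[\pi(f\mid\sigma_y=s)-\pi(f)]
=\frac{\Cov_\pi(f,\sigma_y)}{2\pi(\sigma_y=s)}
\le\frac{CLQ}{(r+1)|R|}.
\label{STEP}
\end{equation}

Start from $\mu_L$, which is a plus state of radius $L$, and repeat this step. When layer $r$ is exhausted we have $U=\Lambda_{r-1}$, which is a plus state of radius $r-1$, and we continue inward. The process ends in the all-up configuration. Layer $r$ has at most $8r+1$ sites, so the sum of eq.~(\ref{STEP}) over all steps gives
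\begin{equation}
f(+)-\mu_L(f)\le CLQ\sum_{r=0}^L\frac1{r+1}\sum_{p=1}^{8r+1}\frac1p
\le CL(\log L)^2Q.
\label{UP}
\end{equation}

Next let $\pi_0$ be $\mu_L$ conditioned on the event that all spins in $\Lambda_{r_0-1}$ are $-1$. This is a minus state of radius $r_0$. Repeat the step outward through the layers $r_0,\dots,L$. The process ends in the all-down configuration, and in the same way
\begin{equation}
\pi_0(f)-f(-)\le CL(\log L)^2Q.
\label{DOWN}
\end{equation}

The event which defines $\pi_0$ has probability at least $p_0=(1+{\rm e}^{8K})^{-|\Lambda_{r_0-1}|}$, and $p_0$ does not depend on $L$. Hence $\mu_L=p_0\pi_0+(1-p_0)\pi'$ for some probability measure $\pi'$, and
\begin{equation}
\mu_L(f)-\pi_0(f)\le(1-p_0)\osc f.
\label{MID}
\end{equation}
Adding eqs.~(\ref{UP}), (\ref{DOWN}) and (\ref{MID}) gives
\[
p_0\osc f\le CL(\log L)^2M_L\,\delta+CL^{-1}(\log L)^2\osc f.
\]
For large $L$ the last term is absorbed in the left side, and eq.~(\ref{MAIN}) follows.
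\end{proof}

We now prove eq.~(\ref{FIN}). The finitely many sizes $L<L_0$ only affect the constant. Let $g$ be increasing, and apply the Proposition to the increasing function
\[
f=\frac1t\int_0^tP_{t'}g\,dt'.
\]
Then $\G f=(P_tg-g)/t$, so $|\G f|\le t^{-1}\osc g$. Moreover $\osc f$ is the time average of $\osc P_{t'}g$, which does not increase with $t'$. Therefore
\[
\osc P_tg\le\osc f\le\frac{T_L}{t}\osc g.
\]
Iterating this bound over intervals of length ${\rm e}T_L$ gives
\begin{equation}
\osc P_tg\le\exp\Big(1-\frac{t}{{\rm e}T_L}\Big)\osc g\qquad(t\ge0).
\label{DECAY}
\end{equation}

Every function is a difference of two increasing functions. Applying eq.~(\ref{DECAY}) to these two parts of a non-constant eigenfunction of $\G$ shows that $\tau_L\le{\rm e}T_L$.

In the order-preserving coupling, all trajectories agree once those started from $+$ and $-$ agree. The probability that these two differ at time $t$ is at most $\frac12\osc P_tg$ with $g=\sum_{x\in\Lambda_L}\sigma_x$. By eq.~(\ref{DECAY}), $t_{\rm mix}(L)\le CT_L\log L$. This proves eq.~(\ref{FIN}).

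\subsection{Infinite lattice}

By attractiveness, freezing the spins outside $\Lambda_L$ at $+1$ can only raise the magnetization. Since $\mu_L(P_t\sigma_0)=\mu_L(\sigma_0)$, eqs.~(\ref{ARM}) and (\ref{DECAY}) give, for every $L\ge L_0$,
\begin{equation}
m(t)\le(P_t\sigma_0)(+)\le CL^{-1/8}+2\exp\Big(1-\frac{t}{{\rm e}T_L}\Big).
\end{equation}
For large $t$, choose the largest $L$ with ${\rm e}T_L\log L\le t$. The second term is then at most $2{\rm e}/L$, and
\[
L\ge c\,\big[t/(\log t)^{7/2}\big]^{8/23}.
\]
This gives $m(t)\le Ct^{-1/23}(\log t)^{7/46}$.

Finally, let $h_t(\sigma)$ be the mean of $\sigma_0(t)$ on the infinite lattice for the initial state $\sigma$. Attractiveness and spin-reversal symmetry give $|h_t|\le m(t)$. By reversibility,
\[
A(t)=\langle h_{t/2}^2\rangle\le m(t/2)^2 .
\]
This proves eq.~(\ref{INF}) and completes the proof of the Theorem.\qed

\section{Summary}

The critical relaxation of the square-lattice Ising model has been bounded with the explicit exponent $z\le23/8$. In terms of the quantity measured in Ref.~\cite{Ito}, the bound is $\beta/z\nu\ge1/23\approx0.0435$, and the Monte Carlo value is about $0.0577$. Table~\ref{TAB} compares the result with earlier work. If the usual definitions of $z$ agree, as dynamic scaling asserts, then together with Ref.~\cite{MSW} the rigorous range narrows from $2\le z<\infty$ to
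\[
2\le z\le2.875 .
\]

The Theorem does not determine the value of $z$. It concerns continuous-time updating, whereas the simulation of Ref.~\cite{Ito} applied the Metropolis rule in sublattice sweeps. The finite-size bounds are proved for the plus boundary condition, while the non-explicit bound of Ref.~\cite{LS} holds for every boundary condition. By comparison of Dirichlet forms, the bound on $\tau_L$ extends to all reversible single-spin-flip rates which are bounded below, attractive or not.

\begin{table}[ht]
\begin{center}
\begin{tabular}{cccc}\hline
year&method&$z$&reference\\\hline
1993&Monte Carlo, non-equilibrium&$2.165\pm0.010$&\cite{Ito}\\
2000&Monte Carlo, finite size&$2.1667(5)$&\cite{NB}\\
2021&$\epsilon$ expansion&$2.14(2)$&\cite{Adz}\\\hline
1969, 1973&variational inequality&$\ge7/4$&\cite{AH}\\
2012&crossing estimates&$<\infty$&\cite{LS}\\
2025&correlation inequalities&$\ge2$&\cite{MSW}\\
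2026&dilation identity&$\le23/8$&this paper\\\hline
\end{tabular}
\end{center}
\caption{Estimates (upper part) and rigorous bounds (lower part) for $z$ in two dimensions.}
\label{TAB}
\end{table}

\section*{Appendix~A}

This appendix proves eq.~(\ref{TAIL}). Let $\pi^+$ be the Gibbs measure on $U$ with all outside spins equal to $+1$. By monotonicity in the boundary condition and spin reversal,
\[
\pi(|M|>b)\le2\pi^+(M>b)\qquad(b>0).
\]
Put $\psi(h)=\log\pi^+({\rm e}^{hM})$ for $h\ge0$.

Let $x\in U$ have norm $p$, and put $q=\min(|p-r|,L+1-p)$. If $q\ge1$, then $x+\Lambda_{q-1}\subset U$ for both kinds of state. Griffiths' inequality and eq.~(\ref{ARM}) give $\pi^+(\sigma_x)\le C(q+1)^{-1/8}$, and this bound is trivial for $q=0$. Each layer has at most $8L$ sites, so
\[
\psi'(0)=\pi^+(M)\le CL\sum_{q=0}^{L}(q+1)^{-1/8}\le CL^{15/8}.
\]

The plus boundary condition acts as a non-negative field on $U$. By the GHS inequality, $\psi''(h)$ is therefore at most $\sum_{x,y\in U}\langle\sigma_x\sigma_y\rangle_U$, where $\langle\cdot\rangle_U$ is the zero-field measure with free boundary condition. For $|x-y|\ge2$, surround $x$ and $y$ by squares of radius $\lfloor|x-y|/2\rfloor-1$, which are disjoint and not adjacent. By Griffiths' inequality, the correlation can only increase if the missing sites and bonds are added and all spins outside the two squares are frozen at $+1$. Eq.~(\ref{ARM}) then gives $\langle\sigma_x\sigma_y\rangle_U\le C(1+|x-y|)^{-1/4}$. Hence
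\[
\psi''(h)\le CL^{15/4}\qquad(h\ge0).
\]

Take $h=L^{-15/8}(\log L)^{1/2}$. Then $\psi(h)\le C_3\log L$ for a constant $C_3$, and $hM_L=\log L$. Markov's inequality gives
\[
\pi^+(M>C_2M_L)\le L^{C_3-C_2}.
\]
The choice $C_2=C_3+6$ proves eq.~(\ref{TAIL}).

\begin{thebibliography}{99}
\bibitem{Ito} N.~Ito, Non-equilibrium relaxation and interface energy of the Ising model, Physica A {\bf 196} (1993) 591.
\bibitem{NB} M.~P.~Nightingale and H.~W.~J.~Bl\"ote, Phys. Rev. B {\bf 62} (2000) 1089.
\bibitem{Adz} L.~Ts.~Adzhemyan et al., The dynamic critical exponent $z$ for 2d and 3d Ising models from five-loop $\epsilon$ expansion, arXiv:2111.04719.
\bibitem{AH} R.~Abe and A.~Hatano, Prog. Theor. Phys. {\bf 41} (1969) 941; B.~I.~Halperin, Phys. Rev. B {\bf 8} (1973) 4437.
\bibitem{MSW} R.~Masaoka, T.~Soejima and H.~Watanabe, Rigorous lower bound of the dynamical critical exponent of the Ising model, J. Stat. Phys. {\bf 192} (2025) 76.
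\bibitem{LS} E.~Lubetzky and A.~Sly, Critical Ising on the square lattice mixes in polynomial time, Commun. Math. Phys. {\bf 313} (2012) 815.
\bibitem{Hu} H.~Hu, Polynomial rate of relaxation for the Glauber dynamics of infinite-volume critical Ising model, arXiv:2410.23974.
\bibitem{GG} S.~Ganguly and R.~Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.
\bibitem{Lig} T.~M.~Liggett, \emph{Interacting Particle Systems} (Springer, 1985), Chapters III and IV.
\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice Systems} (Cambridge University Press, 2017), Chapter 3.
\bibitem{GHS} R.~B.~Griffiths, C.~A.~Hurst and S.~Sherman, J. Math. Phys. {\bf 11} (1970) 790.
\bibitem{DHN} H.~Duminil-Copin, C.~Hongler and P.~Nolin, Commun. Pure Appl. Math. {\bf 64} (2011) 1165.
\bibitem{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov, Ann. of Math. {\bf 181} (2015) 1087.
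\bibitem{Kun} H.~R.~K\"unsch, Z. Wahrsch. verw. Gebiete {\bf 66} (1984) 407.
\bibitem{GB} C.~Godr\`eche and A.~J.~Bray, J. Stat. Mech. (2009) P12016.
\bibitem{SM} M.~J.~Stephen and L.~Mittag, J. Math. Phys. {\bf 13} (1972) 1944.
\bibitem{KS} W.~M.~Koo and H.~Saleur, Nucl. Phys. B {\bf 426} (1994) 459.
\bibitem{Rel} F.~Rellich, Math. Z. {\bf 46} (1940) 635.
\end{thebibliography}

\end{document}
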